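\documentclass[11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath, tikz}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\symm}{{\mathfrak{S}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\KK}{{\mathbb{K}}}
\newcommand{\TTT}{{\mathcal{T}}}
\newcommand{\xx}{{\mathbf{x}}}
\newcommand{\ba}{{\mathbf{a}}}
\newcommand{\II}{{\mathbf{I}}}
\newcommand{\TT}{{\mathbf{T}}}
\newcommand{\maj}{{\mathrm{maj}}}

\begin{document}

\title{Tautological rings of Jacobians and chamber harmonics}
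\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The {\em tautological ring} of a genus $g$ Jacobian, taken modulo algebraic equivalence, is a quotient of an explicit algebra $R_g$ introduced by Polishchuk. We give a monomial basis of $R_g$ indexed by the partitions of $g+1$, proving a conjecture of van der Geer and Kouvidakis. The proof identifies the dual of $R_g$ with a space of reparametrization-invariant jet differentials. We study this space by a form of orbit harmonics in which points are replaced by the chambers of a cube. The method also gives the $GL_N$-character of the invariant jet differentials of unbounded order in every dimension $N$, and it proves conjectures of Wood and Hivert--Thi\'ery on the rational Steenrod algebra.
\end{abstract}

\keywords{tautological ring, Jacobian, jet differential, orbit harmonics}
\maketitle

\begin{figure}[h]
\begin{tikzpicture}[scale=2.4]
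\draw [fill=red!20] (0,0) -- (1,1) -- (0,1) -- cycle;
\draw [fill=blue!20] (0,0) -- (1,1) -- (1,0) -- cycle;
\node at (0.3,0.7) {$C_{12}$};
\node at (0.7,0.3) {$C_{21}$};
\end{tikzpicture}
\caption{The two chambers of the unit square.}
\label{fig:chambers}
\end{figure}

\section{Introduction}
\label{Introduction}

This paper determines the structure of Polishchuk's algebraic model for the tautological ring of a Jacobian. The model has a short definition in terms of one differential operator. We show that its combinatorics is that of integer partitions, and that its dual is a familiar object from the theory of entire curves.

Let $A := \QQ[p_1, p_2, \dots]$. For a partition $\lambda = (\lambda_1 \geq \cdots \geq \lambda_r > 0)$, the monomial $p_\lambda := p_{\lambda_1} \cdots p_{\lambda_r}$ has {\em codimension} $|\lambda|$ and {\em level} $|\lambda| - r$. Write $A^i_{(j)}$ for the piece of codimension $i$ and level $j$, and $A^{>g}$ for the sum of the pieces with $i > g$.

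\begin{defn}
\label{main-definition}
Fix $g \geq 1$ and consider the operator
\begin{equation}
D := -g \frac{\partial}{\partial p_1} + \frac{1}{2} \sum_{m,n \geq 1} \binom{m+n}{n} p_{m+n-1} \frac{\partial^2}{\partial p_m \partial p_n}
\end{equation}
on $A$. Set $I_g := \sum_{r \geq 0} D^r(A^{>g})$ and $R_g := A/I_g$.
\end{defn}

The operator $D$ preserves level and lowers codimension by one, so $R_g$ is bigraded. The subspace $I_g$ is an ideal \cite{Pol1}. Here are the first cases.
\begin{itemize}
\item For $g \leq 2$ we have $R_g = \QQ[p_1]/\langle p_1^{g+1} \rangle$.
\item The ring $R_3$ has basis $1, p_1, p_1^2, p_2, p_1^3$. The new class $p_2$ corresponds to the Ceresa cycle.
\item The ring $R_5$ has dimension $11$, and its relations include $p_2^2 + 6 p_1 p_3 = 0$.
\end{itemize}

The interest of $R_g$ comes from algebraic cycles. Let $C$ be a smooth projective complex curve of genus $g$, embedded in its Jacobian. Consider the ring of rational cycles on the Jacobian modulo algebraic equivalence. The {\em tautological ring} $\TTT(C)$ is the smallest subalgebra which contains $[C]$ and is closed under the Fourier transform and under pullback by multiplication by integers.

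\begin{theorem}
\label{polishchuk-theorem}
(Beauville \cite{Beauville}, Polishchuk \cite{Pol1})
The ring $\TTT(C)$ is generated by the codimension $n$ components $p_n$ of the Fourier transform of $[C]$. The resulting surjection $A \twoheadrightarrow \TTT(C)$ factors through $R_g$.
\end{theorem}

Polishchuk conjectured that $R_g \to \TTT(C)$ is an isomorphism for a generic curve. Moonen \cite{Moonen} studied $R_g$ as an $\mathfrak{sl}_2$-module and computed its bigraded dimensions in low genus. His paper records the following prediction.

\begin{conjecture}
\label{gk-conjecture}
(van der Geer--Kouvidakis, see \cite{Moonen})
For $0 \leq i \leq g$, the dimension of $(R_g)^i_{(j)}$ is the number of partitions of $i$ into $i-j$ parts, each at most $g+1-i$.
\end{conjecture}

We prove Conjecture~\ref{gk-conjecture} for every $g$, in the stronger form that these partitions index a monomial basis.

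\begin{theorem}
\label{main-theorem}
The monomials $p_\lambda$ with $|\lambda| + \lambda_1 \leq g+1$ descend to a basis of $R_g$. In particular, Conjecture~\ref{gk-conjecture} is true, and $\dim R_g$ is the number of partitions of $g+1$.
\end{theorem}

Here the empty partition is allowed. By Theorem~\ref{polishchuk-theorem}, the same monomials span $\TTT(C)$ for every curve $C$ of genus $g$. We do not address whether they are independent in $\TTT(C)$ for generic $C$.

There is a companion ring for rational equivalence. Let $\widetilde{A} := A[q_1, q_2, \dots]$, where $q_n$ has codimension $n$ and level $n$. Put
\begin{equation}
\widetilde{D} := D + \sum_{m,n \geq 1} \binom{m+n-1}{n} q_{m+n-1} \frac{\partial^2}{\partial q_m \partial p_n} - \sum_{n \geq 2} q_{n-1} \frac{\partial}{\partial p_n},
\end{equation}
and set $\widetilde{I}_g := \sum_{r \geq 0} \widetilde{D}^r(\widetilde{A}^{>g})$ and $\widetilde{R}_g := \widetilde{A}/\widetilde{I}_g$. By \cite{Pol2}, the tautological subring of the rational Chow ring of the Jacobian of a pointed curve is a quotient of $\widetilde{R}_g$.

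\begin{theorem}
\label{chow-theorem}
The dimension of $(\widetilde{R}_g)^i_{(j)}$ is the number of pairs of partitions $(\mu,\nu)$ with $|\mu| + |\nu| = g$ such that $\mu$ has $g-i$ parts and $\nu$ has $i-j$ parts.
\end{theorem}

Both theorems pass through jets of curves. An {\em invariant jet differential} in dimension $N$ is a polynomial in the derivatives at $0$ of a germ $f = (f_1, \dots, f_N)$ which is unchanged by reparametrizations tangent to the identity. These polynomials form an algebra $E_N$, graded by the total number of derivatives, or {\em weight}. Demailly \cite{Demailly} introduced this algebra for the study of hyperbolicity. Its subalgebras of bounded order have been computed for small order and dimension \cite{Demailly, Rousseau, Merker}, and B\'erczi and Kirwan \cite{BK} gave a geometric approach to them. We show that $R_g$ is dual to the weight $g$ part of $E_2$, and we compute the character of $E_N$ for all $N$.

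\begin{theorem}
\label{jet-theorem}
Let $\lambda$ be a partition with at most $N$ parts. The irreducible polynomial representation of $GL_N$ indexed by $\lambda$ occurs in the weight $m$ part of $E_N$ with multiplicity equal to the number of standard Young tableaux of shape $\lambda$ and major index $m - |\lambda|$. The degree $n$ part of $E_N$ has dimension $N^n$.
\end{theorem}

Polarizing $E_N$ leads to a deformation of the coinvariant algebra of $\symm_n$. Let $\KK$ be a field of characteristic zero, let $\KK[\xx_n] := \KK[x_1, \dots, x_n]$, and write $\partial_i := \partial/\partial x_i$. For $\kappa \in \KK$, Hivert and Thi\'ery \cite{HT} defined
\begin{equation}
P_j := \sum_{i=1}^n x_i^j (1 + \kappa x_i \partial_i), \qquad
V_{n,\kappa} := \KK[\xx_n] \Big/ \sum_{j \geq 1} P_j \KK[\xx_n].
\end{equation}
At $\kappa = 0$ this is the coinvariant algebra. At $\kappa = 1$ it is the quotient in Wood's hit problem for the rational Steenrod algebra \cite{Wood}. Wood (for $\kappa = 1$) and Hivert--Thi\'ery (in general) conjectured that $V_{n,\kappa}$ is the graded regular representation, apart from certain negative rational $\kappa$. Partial results appear in \cite{HT, BGW, DM}.

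\begin{theorem}
\label{steenrod-theorem}
Suppose that $\kappa$ is not of the form $-r/b$ with integers $1 \leq r \leq n$ and $b \geq r$. The monomials $x_1^{\rho_1} \cdots x_n^{\rho_n}$ with $\rho_i < i$ descend to a basis of $V_{n,\kappa}$, and $V_{n,\kappa} \cong V_{n,0}$ as graded $\symm_n$-modules.
\end{theorem}

Theorem~\ref{steenrod-theorem} overlaps with older work in Lie algebra homology. Feigin and Fuchs \cite{FF} studied tensor products of modules of densities over the Lie algebra spanned by the vector fields $t^{j+1} \, d/dt$ with $j \geq 1$. Staircase monomials and non-resonance conditions already appear there (see also \cite{FKK}), and we claim no priority for the count $n!$ at non-resonant parameters. Our proof is independent of theirs and supplies the $\symm_n$-module structure that the applications need. The case $\kappa = 0$ corresponds to differentially homogeneous polynomials, for which the analogous count $N^n$ is due to Etesse \cite{Etesse}.

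The plan of the proof is taken from Rhoades' work on spanning subspace configurations \cite{Rhoades}. There a cohomology ring is realized as the parabolic invariants of a larger quotient of a polynomial ring. The larger quotient is bounded from above by a set of monomials and from below by {\em orbit harmonics}: its relations are the top degree forms of polynomials vanishing on a finite locus. The locus then reveals the group action, and hence the size of the invariants. Our relations are images of differential operators and do not form an ideal, so a point locus is not available. We use the $n!$ chambers of the cube $[0,1]^n$ instead (Figure~\ref{fig:chambers}). Integration replaces evaluation, and the divergence theorem produces the vanishing.

In {\bf Section~\ref{Background}} we fix notation and state orbit harmonics for spaces of linear functionals. {\bf Section~\ref{Quotient}} applies it to chambers and proves Theorem~\ref{steenrod-theorem}. {\bf Section~\ref{Jets}} treats jet differentials and proves Theorem~\ref{jet-theorem}. In {\bf Section~\ref{Tautological}} we dualize $R_g$ and $\widetilde{R}_g$ and prove Theorems~\ref{main-theorem} and \ref{chow-theorem}. {\bf Section~\ref{Open}} lists some remaining questions.

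\section{Background}
\label{Background}

\subsection{Combinatorics}
A monomial $x_1^{\rho_1} \cdots x_n^{\rho_n}$ is a {\em staircase monomial} if $\rho_i < i$ for all $i$. There are $n!$ of these. We write $e_d$ for the elementary symmetric polynomial of degree $d$ in $x_1, \dots, x_n$.

Let $\alpha = (\alpha_1, \dots, \alpha_N) \in \ZZ_{\geq 0}^N$ have sum $n$. Cut $1, \dots, n$ into consecutive {\em batches} of sizes $\alpha_1, \dots, \alpha_N$, and let $b(i)$ be the number of the batch containing $i$. The parabolic subgroup $\symm_\alpha \subseteq \symm_n$ consists of the permutations which preserve every batch. If $S^\lambda$ is the irreducible $\symm_n$-module indexed by $\lambda$, then $\dim (S^\lambda)^{\symm_\alpha}$ is the Kostka number $K_{\lambda, \alpha}$. This is also the multiplicity of the weight $\alpha$ in the irreducible polynomial $GL_N$-module indexed by $\lambda$.

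The {\em major index} of a standard Young tableau is the sum of those $i$ for which $i+1$ lies in a lower row than $i$. We use two classical facts about the coinvariant algebra $V_{n,0}$.
\begin{enumerate}
\item The staircase monomials form a basis of $V_{n,0}$ \cite{Artin}.
\item The multiplicity of $S^\lambda$ in the degree $d$ part of $V_{n,0}$ is the number of standard tableaux of shape $\lambda$ with major index $d$ (Lusztig--Stanley, see \cite{Stanley}).
\end{enumerate}

\subsection{Orbit harmonics}
Let $W$ be a finite-dimensional $\symm_n$-stable space of linear functionals on $\KK[\xx_n]$. Let $\II(W) \subseteq \KK[\xx_n]$ be their common kernel, and let $\TT(W)$ be the span of the top degree forms of the nonzero elements of $\II(W)$. When $W$ is spanned by point evaluations, these are the ideals used in \cite{GP, Rhoades}. In general they are only subspaces.

The degree $d$ {\em component} of a functional agrees with it on forms of degree $d$ and vanishes on forms of other degrees. A functional is {\em homogeneous} if it equals one of its components.

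\begin{lemma}
\label{harmonics-lemma}
We have $\KK[\xx_n]/\TT(W) \cong W^*$ as ungraded $\symm_n$-modules. The nonzero homogeneous functionals which vanish on $\TT(W)$ are exactly the lowest nonzero components of the nonzero elements of $W$.
\end{lemma}

\begin{proof}
Filter $W^* = \KK[\xx_n]/\II(W)$ by degree. The associated graded module is $\KK[\xx_n]/\TT(W)$, so the first statement follows from complete reducibility. The dual filtration of $W$ consists of the subspaces of functionals which vanish in degrees below $d$. Its $d^{th}$ quotient is therefore dual to the degree $d$ part of $\KK[\xx_n]/\TT(W)$, which is the second statement.
\end{proof}

\subsection{Jets}
Let $J_N$ be the polynomial ring over $\KK$ in variables $c_{b,\rho}$ for $1 \leq b \leq N$ and $\rho \geq 1$. We regard its elements as functions $Q(f)$ of the formal curve
\begin{equation}
f = (f_1, \dots, f_N), \qquad f_b(t) = \sum_{\rho \geq 1} c_{b,\rho} t^\rho.
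\end{equation}
The variable $c_{b,\rho}$ has {\em weight} $\rho$. A monomial has {\em multidegree} $\alpha$ if it has degree $\alpha_b$ in the coefficients of $f_b$ for each $b$. The group $GL_N$ acts on $J_N$ by linear substitutions of $f_1, \dots, f_N$, and the multidegree records the action of the diagonal torus.

The algebra $E_N \subseteq J_N$ consists of those $Q$ with $Q(f \circ \phi) = Q(f)$ for all power series $\phi(t) = t + O(t^2)$. On polynomials of bounded weight, the group of such $\phi$ acts through a unipotent algebraic group. Its Lie algebra is spanned by the derivations $\delta_k$ defined by $\delta_k f_b = t^{k+1} f_b'$. Consequently $Q \in E_N$ if and only if $\delta_k Q = 0$ for all $k \geq 1$.

\section{Quotient spaces}
\label{Quotient}

It is convenient to reverse the order of the two factors in $P_j$. For the induction, we also give each variable its own parameter.

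\begin{defn}
\label{quotient-definition}
For $\ba = (a_1, \dots, a_n) \in \KK^n$ and $j \geq 0$, define an operator on $\KK[\xx_n]$ by
\begin{equation}
L_j^{\ba} F := \sum_{i=1}^n (x_i \partial_i + a_i)(x_i^j F).
\end{equation}
Let $H_\ba := \sum_{j \geq 1} L_j^\ba \KK[\xx_n]$ and $M_\ba := \KK[\xx_n]/H_\ba$. When $\ba = (a, \dots, a)$, we write $L_j$, $H_{n,a}$, and $M_{n,a}$.
\end{defn}

The operator $L_j^\ba$ raises degree by $j$, so $M_\ba$ is graded. The space $M_{n,a}$ is a graded $\symm_n$-module.

\subsection{A locus of chambers}
In this subsection $a$ is a positive integer.

\begin{defn}
\label{locus-definition}
For $\pi \in \symm_n$, let $C_\pi$ be the chamber $0 < x_{\pi(1)} < \cdots < x_{\pi(n)} < 1$. Put $w := (x_1 \cdots x_n)^{a-1}$. Let $W_{n,a}$ be the span of the $n!$ functionals
\begin{equation}
F \mapsto \int_{C_\pi} F w \, dx_1 \cdots dx_n.
\end{equation}
\end{defn}

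These integrals are rational on monomials, so they make sense over $\KK$.

\begin{lemma}
\label{containment}
The $\symm_n$-module $W_{n,a}$ is the regular representation, and $H_{n,a} \subseteq \TT(W_{n,a})$.
\end{lemma}

\begin{proof}
Both statements may be checked over $\QQ$. Suppose a linear combination of the functionals is zero. The corresponding step function on the cube, multiplied by $w$, is then orthogonal to every polynomial. By the Weierstrass approximation theorem it vanishes almost everywhere, so the combination is trivial. Since $\symm_n$ permutes the chambers simply transitively, $W_{n,a}$ is the regular representation.

Let $F$ be homogeneous and let $j \geq 1$. The identity $\partial_i(x_i w G) = w (x_i \partial_i + a) G$ gives
\begin{equation}
\label{divergence}
w \cdot (L_j F - L_{j-1} F) = \sum_{i=1}^n \partial_i \big( x_i^j (x_i - 1) w F \big).
\end{equation}
The right side is the divergence of the vector field with $i^{th}$ component $x_i^j(x_i-1)wF$. This component vanishes on $x_i = 0$ and on $x_i = 1$, and the $i^{th}$ and $l^{th}$ components agree on $x_i = x_l$. The field is therefore tangent to every facet of every chamber. By the divergence theorem, \eqref{divergence} integrates to zero over each $C_\pi$, so that $L_j F - L_{j-1} F \in \II(W_{n,a})$. If $L_j F \neq 0$, it is the top degree form of this polynomial.
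\end{proof}

\subsection{Staircase monomials}
Call $\ba \in \KK^n$ {\em non-resonant} if for every nonempty subset $S \subseteq \{1, \dots, n\}$ we have
\begin{equation}
\sum_{i \in S} (a_i + 1) \notin \{0, -1, -2, \dots \}.
\end{equation}
This property survives deleting an entry and adding nonnegative integers to entries. The next proof adapts a standard filtration of the coinvariant algebra.

\begin{lemma}
\label{spanning}
If $\ba$ is non-resonant, the staircase monomials span $M_\ba$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n = 0$ being trivial. For $0 \leq i \leq n$, let $U_i := x_{i+1} \cdots x_n \KK[\xx_n]$, so that $U_0 \subseteq U_1 \subseteq \cdots \subseteq U_n = \KK[\xx_n]$.

We first show that $U_0 \subseteq H_\ba$. For each $i$ we have $\sum_{j=0}^n (-1)^j x_i^j e_{n-j} = \prod_{l=1}^n (x_l - x_i) = 0$. Multiply by a homogeneous polynomial $G$, apply $x_i \partial_i + a_i$, and sum over $i$. The result is
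\begin{equation}
\sum_{j=0}^n (-1)^j L_j^\ba (e_{n-j} G) = 0.
\end{equation}
The terms with $j \geq 1$ lie in $H_\ba$. The term with $j = 0$ is $(\deg G + n + a_1 + \cdots + a_n) \, e_n G$, and the scalar is nonzero by non-resonance. Hence $e_n G \in H_\ba$.

Now fix $1 \leq i \leq n$. Let $\xx'$ be the list of variables with $x_i$ removed, and let
\begin{equation*}
\ba' := (a_1, \dots, a_{i-1}, a_{i+1} + 1, \dots, a_n + 1).
\end{equation*}
For $G \in \KK[\xx']$ and $j \geq 1$ we have
\begin{equation}
L_j^\ba (x_{i+1} \cdots x_n G) = x_{i+1} \cdots x_n \big( L_j^{\ba'} G + (a_i + j) x_i^j G \big).
\end{equation}
It follows that $x_{i+1} \cdots x_n H_{\ba'} \subseteq H_\ba + U_{i-1}$. We also have $U_i = x_{i+1} \cdots x_n \KK[\xx'] + U_{i-1}$.

The vector $\ba'$ is non-resonant. By induction, $\KK[\xx']$ is spanned modulo $H_{\ba'}$ by the monomials in which $x_l$ has exponent less than $l$ for $l < i$ and less than $l - 1$ for $l > i$. Multiplying such a monomial by $x_{i+1} \cdots x_n$ gives a staircase monomial. Thus staircase monomials span $U_i$ modulo $H_\ba + U_{i-1}$, and the lemma follows.
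\end{proof}

\subsection{The structure of $M_{n,a}$}
The two bounds agree.

\begin{theorem}
\label{structure-theorem}
Let $a$ be a positive integer. Then $H_{n,a} = \TT(W_{n,a})$, the staircase monomials form a basis of $M_{n,a}$, and $M_{n,a}$ is the regular representation of $\symm_n$.
\end{theorem}

\begin{proof}
Lemmas~\ref{spanning}, \ref{containment}, and \ref{harmonics-lemma} give
\begin{equation}
n! \geq \dim M_{n,a} \geq \dim \KK[\xx_n]/\TT(W_{n,a}) = n!.
\end{equation}
Equality holds throughout, which proves the first two assertions. The third follows from Lemmas~\ref{harmonics-lemma} and \ref{containment}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{steenrod-theorem}]
Let $\kappa \neq 0$ satisfy the hypothesis and put $a := 1/\kappa$. The hypothesis says exactly that $(a, \dots, a)$ is non-resonant. In particular, $a \notin \{0, -1, -2, \dots\}$. The operator $\Phi := \prod_{i=1}^n (x_i \partial_i + a)$ therefore multiplies each monomial by a nonzero scalar. It commutes with $\symm_n$ and satisfies $\Phi \circ (a P_j) = L_j \circ \Phi$. Hence it induces an isomorphism of graded $\symm_n$-modules
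\begin{equation}
\label{phi-isomorphism}
V_{n,\kappa} \cong M_{n,a},
\end{equation}
and Lemma~\ref{spanning} shows that the staircase monomials span $V_{n,\kappa}$. They also span $V_{n,0}$.

Fix a degree $d$. For arbitrary $\kappa$, let $m_\lambda(\kappa)$ be the multiplicity of $S^\lambda$ in the degree $d$ part of $V_{n,\kappa}$. This is the dimension of the cokernel of a matrix whose entries are polynomials in $\kappa$. So there are integers $m_\lambda$ such that $m_\lambda(\kappa) \geq m_\lambda$ for all $\kappa$, with equality for all but finitely many $\kappa$. Apply Theorem~\ref{structure-theorem} with $\kappa = 1/a$ for a large integer $a$. We find that $\sum_\lambda m_\lambda \dim S^\lambda$ is the number of staircase monomials of degree $d$.

It follows that whenever the staircase monomials span $V_{n,\kappa}$, they are independent and $m_\lambda(\kappa) = m_\lambda$ for all $\lambda$. This applies to every $\kappa$ in the theorem, including $\kappa = 0$.
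\end{proof}

\section{Jet differentials}
\label{Jets}

\subsection{Polarization}
Let $\alpha \in \ZZ_{\geq 0}^N$ have sum $n$. A homogeneous functional $\Lambda$ on $\KK[\xx_n]$ extends to power series. If $\Lambda$ is $\symm_\alpha$-invariant, we define
\begin{equation}
\label{polarization-formula}
Q_\Lambda(f) := \Lambda \big( f'_{b(1)}(x_1) \cdots f'_{b(n)}(x_n) \big) \in J_N.
\end{equation}

\begin{proposition}
\label{polarization}
The map $\Lambda \mapsto Q_\Lambda$ is an isomorphism from the $\symm_\alpha$-invariant homogeneous functionals of degree $j$ onto the part of $J_N$ of multidegree $\alpha$ and weight $n+j$. We have $Q_\Lambda \in E_N$ if and only if $\Lambda$ vanishes on $H_{n,1}$. Consequently, the part of $E_N$ of multidegree $\alpha$ and weight $n+j$ is dual to the degree $j$ part of $(M_{n,1})^{\symm_\alpha}$.
\end{proposition}

\begin{proof}
The coefficient of $x_1^{\rho_1} \cdots x_n^{\rho_n}$ in the product in \eqref{polarization-formula} is $\prod_i (\rho_i + 1) c_{b(i), \rho_i + 1}$. This matches $\symm_\alpha$-orbits of monomials of degree $j$ with monomials of $J_N$ of multidegree $\alpha$ and weight $n + j$. The first statement follows.

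We have $\delta_k f_b' = (t^{k+1} f_b')' = (t \frac{d}{dt} + 1)(t^k f_b')$. The Leibniz rule gives $\delta_k Q_\Lambda = Q_{\Lambda \circ L_k}$, where $L_k$ has parameter $a = 1$. The functional $\Lambda \circ L_k$ is again homogeneous and $\symm_\alpha$-invariant. By the first statement, $\delta_k Q_\Lambda = 0$ if and only if $\Lambda \circ L_k = 0$.
\end{proof}

\subsection{The character of $E_N$}

\begin{proof}[Proof of Theorem~\ref{jet-theorem}]
Let $s_{\lambda,j}$ be the number of standard tableaux of shape $\lambda \vdash n$ with major index $j$. By Theorem~\ref{steenrod-theorem} and \eqref{phi-isomorphism}, we have $M_{n,1} \cong V_{n,0}$ as graded $\symm_n$-modules. Proposition~\ref{polarization} then shows that the part of $E_N$ of multidegree $\alpha$ and weight $n+j$ has dimension $\sum_{\lambda \vdash n} s_{\lambda,j} K_{\lambda,\alpha}$. A polynomial $GL_N$-module is determined by its weight multiplicities, so the first assertion follows. Summing over $j$ gives $n!/(\alpha_1! \cdots \alpha_N!)$, and summing this over $\alpha$ gives $N^n$.
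\end{proof}

The chambers also produce the invariants themselves. For a word $v = v_1 \cdots v_n$ in the letters $1, \dots, N$, Chen's iterated integral \cite{Chen} is the power series in $\varepsilon$ given by
\begin{equation}
S_v(f;\varepsilon) := \int_{0 < t_1 < \cdots < t_n < \varepsilon} f'_{v_1}(t_1) \cdots f'_{v_n}(t_n) \, dt_1 \cdots dt_n.
\end{equation}

\begin{corollary}
\label{signature-corollary}
For every $Q \in E_N$ of degree $n$ and weight $m$, some linear combination of the $S_v$ with $v$ of length $n$ has the form $\varepsilon^m Q(f) + O(\varepsilon^{m+1})$.
\end{corollary}

\begin{proof}
We may assume that $Q = Q_\Lambda$ is nonzero of multidegree $\alpha$. By Proposition~\ref{polarization}, Theorem~\ref{structure-theorem}, and Lemma~\ref{harmonics-lemma}, the functional $\Lambda$ is the lowest component of an element of $W_{n,1}$. Apply this element to $\varepsilon^n \prod_i f'_{b(i)}(\varepsilon x_i)$. The result is $\varepsilon^m Q(f) + O(\varepsilon^{m+1})$, and each chamber contributes a multiple of one $S_v$.
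\end{proof}

For example, $S_{12} - S_{21} = \frac{\varepsilon^3}{6} (f_1' f_2'' - f_1'' f_2')(0) + O(\varepsilon^4)$.

\section{Tautological rings}
\label{Tautological}

\subsection{Duality}
From now on $\KK = \QQ$ and $N = 2$. Put $u := c_{1,1} = f_1'(0)$. After inverting $u$, there are unique power series $y(s) = \sum_{n \geq 1} y_n s^n$ and $z(s) = \sum_{n \geq 1} z_n s^n$ such that
\begin{equation}
\label{coordinates}
f_2(t) = y(f_1(t)), \qquad f_1'(t) = u \exp z(f_1(t)).
\end{equation}
Thus $y$ describes the curve as a graph, while $u$ and $z$ record its speed. Conversely, \eqref{coordinates} determines the coefficients of $f$ recursively as polynomials in $u$, the $y_n$, and the $z_n$. Therefore
\begin{equation}
J_2[u^{-1}] = \QQ[u^{\pm 1}, y_1, y_2, \dots, z_1, z_2, \dots]
\end{equation}
with algebraically independent generators. Rescaling $t$, $f_1$, and $f_2$ in \eqref{coordinates} shows that $u, y_n, z_n$ have weights $1, 0, 0$ and multidegrees $(1,0)$, $(-n,1)$, $(-n,0)$, respectively.

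Give $y_n$ the codimension and level of $p_n$, and give $z_n$ those of $q_n$. We record two consequences of \eqref{coordinates}.
\begin{enumerate}
\item The elements of $J_2[u^{-1}]$ of weight $g$ and multidegree $(g-i,i-j)$ are the products $u^g P$, where $P \in \QQ[y,z]$ has codimension $i$ and level $j$.
\item Such an element is invariant under reparametrizations tangent to the identity if and only if $P \in \QQ[y]$. Indeed, these reparametrizations fix $u$ and $y$, and one of them brings $f_1$ to the form $ut$, where $z = 0$.
\end{enumerate}

We pair $\widetilde{A}$ with $\QQ[y,z]$ as follows. To compute $\langle F, P \rangle$, substitute
\begin{equation}
p_n = \frac{1}{n!} \frac{\partial}{\partial y_n}, \qquad q_n = \frac{1}{n!} \frac{\partial}{\partial z_n}
\end{equation}
in $F$, apply the resulting operator to $P$, and take the constant term. This pairing is perfect in each bidegree. It restricts to a perfect pairing of $A$ with $\QQ[y]$ in each bidegree.

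Let $X$ be the derivation of $J_2[u^{-1}]$ defined by $X f_1 = f_2$ and $X f_2 = 0$. It preserves weight, so there is an operator $X_g$ on $\QQ[y,z]$ with $X(u^g P) = u^g X_g P$.

\begin{lemma}
\label{adjoint}
We have $\langle \widetilde{D} F, P \rangle = - \langle F, X_g P \rangle$ for $F \in \widetilde{A}$ and $P \in \QQ[y,z]$. The operator $X_g$ preserves $\QQ[y]$, and its restriction is adjoint to $-D$.
\end{lemma}

\begin{proof}
We have $Xu = c_{2,1} = u y_1$. Apply $X$ to the first equation of \eqref{coordinates}, and take the logarithmic derivative of the second with respect to $X$. Using $f_2'/f_1' = y'(f_1)$, we obtain
\begin{equation}
Xy = -y y', \qquad Xz = y' - y_1 - y z'.
\end{equation}
Comparing coefficients gives
\begin{equation}
X_g = g y_1 - \frac{1}{2} \sum_{m,n \geq 1} (m+n) y_m y_n \frac{\partial}{\partial y_{m+n-1}}
+ \sum_{n \geq 2} n y_n \frac{\partial}{\partial z_{n-1}}
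- \sum_{m,n \geq 1} m z_m y_n \frac{\partial}{\partial z_{m+n-1}}.
\end{equation}
Multiplication by $y_n$ is adjoint to $\frac{1}{n!} \frac{\partial}{\partial p_n}$, and $\frac{\partial}{\partial y_n}$ is adjoint to multiplication by $n! \, p_n$. The same holds for $z_n$ and $q_n$. On passing to adjoints, the coefficients in the three sums become
\begin{equation*}
\frac{(m+n)(m+n-1)!}{m! \, n!} = \binom{m+n}{n}, \qquad
\frac{n (n-1)!}{n!} = 1, \qquad
\frac{m (m+n-1)!}{m! \, n!} = \binom{m+n-1}{n}.
\end{equation*}
So the adjoint of $X_g$ is $-\widetilde{D}$. The last two sums annihilate $\QQ[y]$, which gives the statement about $D$.
\end{proof}

\begin{proposition}
\label{duality}
For $P \in \QQ[y,z]$ of codimension $i$, the following are equivalent.
\begin{enumerate}
\item $P$ is orthogonal to $\widetilde{I}_g$.
\item $X_g^r P = 0$ for some $r \geq 0$.
\item $u^g P \in J_2$.
\end{enumerate}
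For $P \in \QQ[y]$, the same holds with $I_g$ in place of $\widetilde{I}_g$. Consequently, $(\widetilde{R}_g)^i_{(j)}$ is dual to the part of $J_2$ of weight $g$ and multidegree $(g-i,i-j)$, and $(R_g)^i_{(j)}$ is dual to the corresponding part of $E_2$.
\end{proposition}

\begin{proof}
The operator $X_g$ raises codimension by one. By Lemma~\ref{adjoint}, condition (1) says that $X_g^r P = 0$ for all $r \geq 0$ with $i + r > g$. The same is true for $I_g$ when $P \in \QQ[y]$. In particular, (1) implies (2).

Suppose (3) fails. Write $u^g P = u^{-s} B$, where $s \geq 1$ and $B \in J_2$ is not divisible by $u$. Then
\begin{equation}
X(u^{-s} B) = u^{-s-1} \big( u \, XB - s \, c_{2,1} B \big),
\end{equation}
and the polynomial in parentheses is again not divisible by $u$. By iteration, no power of $X$ annihilates $u^g P$. Hence (2) implies (3).

If (3) holds, then $u^g P$ is a polynomial of degree $g - i$ in the coefficients of $f_1$. The derivation $X$ preserves $J_2$ and lowers this degree by one. So $X^r(u^g P) = 0$ for $r > g - i$, which is (1). The last sentence now follows from the two consequences of \eqref{coordinates} listed above.
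\end{proof}

The equivalence of (1) and (2) gives the alternative description $I_g = \bigcap_{r \geq 0} D^r(A)$. Condition (3) explains why $I_g$ and $\widetilde{I}_g$ are ideals. In the coordinates $(u,y,z)$, the operator $\partial/\partial y_n$ is the derivation $(f_1,f_2) \mapsto (0, f_1^n)$, and $\partial/\partial z_n$ is the derivation $f_b \mapsto f_b' \int_0^t f_1^n$. Both preserve $J_2$.

\begin{proof}[Proof of Theorem~\ref{chow-theorem}]
The monomials of $J_2$ of weight $g$ and multidegree $(g-i,i-j)$ are the products $\prod_l c_{1,\mu_l} \prod_l c_{2,\nu_l}$ for the pairs $(\mu,\nu)$ in the statement. Apply Proposition~\ref{duality}.
\end{proof}

\subsection{The ring $R_g$}
We can now prove the main result, which we restate by bidegree.

\medskip
\noindent
{\bf Theorem~\ref{main-theorem}.}
{\em For $0 \leq j \leq i \leq g$, the monomials $p_\lambda$, where $\lambda$ is a partition of $i$ into $i-j$ parts of size at most $g+1-i$, form a basis of $(R_g)^i_{(j)}$. The total dimension of $R_g$ is the number of partitions of $g+1$.}

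\begin{proof}
Put $n := g - j$, $r := i - j$, and $\alpha := (n-r,r) = (g-i,i-j)$. For a partition $\lambda$ with exactly $r$ parts, let $m_\lambda \in \QQ[\xx_n]$ be the sum of the distinct monomials in the $\symm_\alpha$-orbit of
\begin{equation}
\label{orbit-monomial}
x_{n-r+1}^{\lambda_1 - 1} \cdots x_n^{\lambda_r - 1}.
\end{equation}

{\bf Claim:} {\em The $m_\lambda$ with $\lambda_1 \leq n-r+1$ descend to a basis of $(M_{n,1})^{\symm_\alpha}$.}

Every monomial of such an $m_\lambda$ involves only variables $x_l$ with $l > n-r$, and has exponents at most $n-r$. It is therefore a staircase monomial. Different $\lambda$ contribute disjoint sets of monomials, so these $m_\lambda$ are linearly independent in $M_{n,1}$ by Theorem~\ref{structure-theorem}. There are $\binom{n}{r}$ of them. By the same theorem, $M_{n,1}$ is the regular representation, whose $\symm_\alpha$-invariants have dimension $\binom{n}{r}$. This proves the claim.

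Let $\Lambda$ be an $\symm_\alpha$-invariant homogeneous functional of degree $j$ which vanishes on $H_{n,1}$. Write $Q_\Lambda = u^g P_\Lambda$. By Propositions~\ref{polarization} and \ref{duality}, the map $\Lambda \mapsto P_\Lambda$ identifies the dual of the degree $j$ part of $(M_{n,1})^{\symm_\alpha}$ with the dual of $(R_g)^i_{(j)}$. Substituting $f = (t, y(t))$ in \eqref{polarization-formula} gives
\begin{equation}
P_\Lambda = \Lambda \big( y'(x_{n-r+1}) \cdots y'(x_n) \big).
\end{equation}
Since $\Lambda$ is symmetric in the last $r$ variables, for any partition $\lambda$ of $i$ with $r$ parts we get
\begin{equation}
\langle p_\lambda, P_\Lambda \rangle
= \frac{r!}{(\lambda_1 - 1)! \cdots (\lambda_r - 1)!} \, \Lambda \big( x_{n-r+1}^{\lambda_1 - 1} \cdots x_n^{\lambda_r - 1} \big)
= \gamma_\lambda \, \Lambda(m_\lambda),
\end{equation}
where $\gamma_\lambda$ is a positive rational number independent of $\Lambda$. Hence $p_\lambda \mapsto \gamma_\lambda m_\lambda$ defines an isomorphism from $(R_g)^i_{(j)}$ onto the degree $j$ part of $(M_{n,1})^{\symm_\alpha}$.

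The monomial \eqref{orbit-monomial} has degree $j$ exactly when $|\lambda| = i$, and $n-r+1 = g+1-i$. The claim therefore gives the stated basis. Finally, placing a new first part $g + 1 - |\lambda|$ in front of $\lambda$ is a bijection from the set of all basis indices onto the partitions of $g+1$.
\end{proof}

\begin{example}
Let $g = 5$. We have $X_5 y_3 = y_1 y_3 - 2 y_2^2$ and $X_5^2 y_3 = 0$. By Theorem~\ref{main-theorem}, the space $(R_5)^4_{(2)}$ has basis $p_2^2$, so its dual is spanned by $y_1 y_3 - 2 y_2^2$. This polynomial pairs to $1/6$ with $p_1 p_3$ and to $-1$ with $p_2^2$. We recover the relation $p_2^2 + 6 p_1 p_3 = 0$ from the introduction.
\end{example}

\section{Open Problems}
\label{Open}

Theorem~\ref{main-theorem} turns Polishchuk's conjecture into a statement about explicit cycles.

\begin{problem}
For a very general curve $C$ of genus $g$, decide whether the classes $p_\lambda$ with $|\lambda| + \lambda_1 \leq g+1$ are linearly independent in $\TTT(C)$.
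\end{problem}

Theorem~\ref{jet-theorem} places no bound on the order of the derivatives. Such a bound has a meaning on the Jacobian side. An invariant $u^g P$ involves only derivatives of order at most $k$ exactly when $P \in \QQ[y_1, \dots, y_k]$. By Proposition~\ref{duality}, the weight $g$ invariants of order at most $k$ are therefore dual to $R_g/\langle p_{k+1}, p_{k+2}, \dots \rangle$. Colombo and van Geemen \cite{CvG} showed that the classes $p_{k+1}, p_{k+2}, \dots$ vanish in $\TTT(C)$ when $C$ admits a map of degree $k+1$ to $\mathbb{P}^1$. So the order filtration on jets corresponds to gonality.

\begin{problem}
Find the bigraded dimensions of $R_g/\langle p_{k+1}, p_{k+2}, \dots \rangle$. More generally, find the graded $\symm_n$-character of $\KK[\xx_n]/(H_{n,1} + \langle x_1^k, \dots, x_n^k \rangle)$.
\end{problem}

Some of the parameters excluded from Theorem~\ref{steenrod-theorem} are known to be exceptional \cite{HT, BGW}. Our argument does not decide the status of the others.

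\begin{problem}
For which $\kappa = -r/b$ with $1 \leq r \leq n$ and $b \geq r$ is $\dim V_{n,\kappa} = n!$?
\end{problem}

\end{document}
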